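\documentclass[envcountsame,runningheads,11pt]{llncs}
\usepackage[utf8]{inputenc}
\usepackage{a4}
\usepackage{amsmath,amssymb}

\newtheorem{fact}[theorem]{Fact}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{myexample}[theorem]{Example}
\newtheorem{myremark}[theorem]{Remark}
\newtheorem{myquestion}[theorem]{Question}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\ball}{\operatorname{B}}
\newcommand{\cball}{\overline{\operatorname{B}}}
\newcommand{\uni}{\operatorname{uni}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\lip}[1]{\|#1\|_{\mathrm{Lip}}}

\title{Metric Dimension Reduction beyond the Maximum Norm \\
and Approximation of Sparse Lipschitz Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Metric Dimension Reduction beyond the Maximum Norm}
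\institute{}

\begin{document}
\maketitle

\begin{abstract}
Johnson and Lindenstrauss (1984) asked how many dimensions a normed space needs in order to
contain a given $n$-point metric space with distortion $D$. The best exponent in the literature
is that of Matou\v{s}ek (1996), who embeds into $\ell_\infty$ of dimension about
$n^{1/\lfloor(D+1)/2\rfloor}$. Under the Erd\H{o}s Girth Conjecture this is optimal if
\emph{one} normed space has to serve all $n$-point metrics. The original problem, however, lets
the norm depend on the metric, and it has remained open whether this freedom lowers the exponent.
\par
We show that it does. For every fixed integer $k\geq2$ and every $0<\varepsilon\leq1$, each
$n$-point metric space embeds with distortion $2k-2+\varepsilon$ into a normed space of dimension
$\calO(\varepsilon^{-2}n^{1/k}\log^3n)$. The exponent thus becomes $1/\lceil D/2\rceil$, a
polynomial saving on each of the intervals $2k-2<D<2k-1$. For instance distortion $4+\varepsilon$
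is attained in dimension about $n^{1/3}$, where every single space serving all metrics needs
dimension $\Omega(\sqrt{n})$.
\par
The main tool is an approximation theorem: on an arbitrary finite metric space, polynomially many
Lipschitz functions with supports of size $M$ are close, in the Lipschitz seminorm, to one linear
space of dimension nearly linear in $M$. We do not determine the optimal exponent for $D\geq3$.
\end{abstract}

\setcounter{tocdepth}{2}
\renewcommand{\contentsname}{}
\section*{Table of Contents}
\begin{center}\small
\begin{minipage}[c]{0.98\textwidth}\vspace*{-8ex}%
\tableofcontents
\end{minipage}
\end{center}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Motivation, Known Bounds, and Summary of Results}

Turning the points of a finite metric space into vectors makes linear methods available, at a
cost that grows with the number of coordinates. How many coordinates are needed depends on the
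error one tolerates and on the norm one uses:
\begin{itemize}
\item
Listing the distances to all $n$ points gives an isometric copy in $\ell_\infty^n$.
\item
Listing the distances to $\calO(kn^{1/k}\log n)$ random subsets gives a copy in $\ell_\infty$
whose distances are correct up to the factor $2k-1$ \cite{Mat96}.
\item
In the Euclidean norm $\calO(\log n)$ coordinates suffice, with an error factor $\calO(\log n)$
\cite{Bou85,JL84}.
\item
For an error factor below $2$, some metrics need $\Omega(n)$ coordinates whichever norm is
chosen \cite{AR92}.
\end{itemize}
The first three constructions fix the norm in advance. The problem of Johnson and Lindenstrauss
\cite{JL84}, like the lower bound in the last item, allows a norm designed for the metric at hand.

Can such a norm be substantially more economical than the maximum norm, in the worst case?
We answer this affirmatively. Every step of Matou\v{s}ek's trade-off between distortion and
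dimension can be moved from the odd integer $2k-1$ down to just above the even integer $2k-2$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Universal and Individual Host Spaces}

All vector spaces are real, and all metric spaces are finite with $n\geq2$ points.

\begin{definition}
\label{d:Dimension}
\begin{enumerate}
\item[a)]
A metric space $(X,d)$ \emph{embeds with distortion $D$} into the normed space $Z$ if some
$\Phi:X\to Z$ satisfies
\[ d(x,y)/D \;\leq\; \|\Phi(x)-\Phi(y)\| \;\leq\; d(x,y) \qquad\text{for all } x,y\in X \enspace. \]
\item[b)]
The \emph{universal} dimension $\uni(n,D)$ is the least dimension of a normed space into which
all $n$-point metric spaces embed with distortion $D$.
\item[c)]
The \emph{individual} dimension $\ind(n,D)$ is the least $t$ such that each $n$-point metric space
embeds with distortion $D$ into some normed space of dimension at most $t$.
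\end{enumerate}
\end{definition}
Clearly $\ind\leq\uni$. The quantity asked for in \cite{JL84} is $\ind$; see \cite{Nao18} for a survey.

\begin{fact}
\label{f:Known}
Let $D\geq1$ be fixed and $n\to\infty$.
\begin{enumerate}
\item[a)]
$\uni(n,D)\leq\calO\big(n^{1/\lfloor(D+1)/2\rfloor}\log n\big)$, with $\ell_\infty$ as host
{\rm\cite{Mat96}}.
\item[b)]
Suppose there are $n$-vertex graphs with $\Omega(n^{1+1/j})$ edges and girth at least $2j+2$.
Then $\uni(n,D)\geq\Omega(n^{1/j})$ for $D<2j+1$; see {\rm\cite{Mat96}} and
{\rm\cite[Chapter~15]{Mat02}}. Such graphs exist for $j\in\{1,2,3,5\}$, and the
\emph{Erd\H{o}s Girth Conjecture} asserts that they exist for all $j$.
\item[c)]
$\ind(n,D)\geq\Omega(n)$ for $D<2$ {\rm\cite{AR92}}, and $\ind(n,D)\geq\Omega(n^{1/(2D)})$ for
every $D$ {\rm\cite{Mat96}}.
\end{enumerate}
\end{fact}
Items~a) and b) determine the exponent of $\uni$ up to the Girth Conjecture. For $\ind$, we know of
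no published upper bound with a smaller exponent than the one inherited from Item~a).

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Summary of Results}

\begin{enumerate}
\item[a)]
For every fixed $D>2$,
\[ \ind(n,D)\;\leq\;\calO\big(n^{1/\lceil D/2\rceil}\log^3n\big) \enspace. \]
This improves Fact~\ref{f:Known}a) by a power of $n$ whenever $2k-2<D<2k-1$ for some integer $k$.
For the remaining $D$ the two exponents agree.
\item[b)]
Individual hosts are polynomially smaller than universal ones, and in particular than
$\ell_\infty$, for all $D$ in $(2,3)\cup(4,5)\cup(6,7)\cup(10,11)$. Under the Girth Conjecture the
same holds on every interval $(2k-2,2k-1)$.
\item[c)]
Given polynomially many $1$-Lipschitz functions on $X$, each non-zero on at most $M$ points, some
linear space of dimension $\calO(\delta^{-2}M\log^2(2M)\log n)$ approximates all of them up to
$\delta$ in the Lipschitz seminorm. The bound does not involve the ratio between the largest and
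the smallest distance in $X$.
\end{enumerate}
Precise statements are Theorem~\ref{t:Main}, Corollary~\ref{c:Separation}, and
Theorem~\ref{t:Sparse}. The following table compares the exponents of $n$; the starred entry
depends on the Girth Conjecture.
\begin{center}
\renewcommand{\arraystretch}{1.2}\setlength{\tabcolsep}{6pt}
\begin{tabular}{l|ccccc}
distortion $D$ in & $(2,3)$ & $(4,5)$ & $(6,7)$ & $(8,9)$ & $(10,11)$ \\ \hline
previous upper bound on $\ind$ & $1$ & $1/2$ & $1/3$ & $1/4$ & $1/5$ \\
lower bound on $\uni$ & $1$ & $1/2$ & $1/3$ & $1/4^*$ & $1/5$ \\
new upper bound on $\ind$ & $1/2$ & $1/3$ & $1/4$ & $1/5$ & $1/6$
\end{tabular}
\end{center}
These results settle whether the freedom to choose the norm helps. They fall short of determining
the growth of $\ind(n,D)$: the new exponent is optimal for $2<D<3$, but for $D\geq3$ a gap to the
known lower bounds remains.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
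\subsection{Earlier Work, Ideas, and Methods}
\label{ss:Related}

Bourgain \cite{Bou85} introduced distances to random subsets as coordinates. Johnson,
Lindenstrauss, and Schechtman \cite{JLS87} obtained dimension $n^{\calO(1/D)}$ in a norm depending
on the metric. Matou\v{s}ek then improved their bound using the maximum norm only, first to
exponent $3/D$ \cite{Mat92} and then to Fact~\ref{f:Known}a). The latter is the closest
predecessor of our result. Its proof compares balls of growing radii centred alternately at the
two points to be separated, a pattern that also underlies the distance oracles of Thorup and Zwick
\cite{TZ05}. Lemma~\ref{l:Tests}b+c) below is his argument with a different first step.

In $\ell_\infty^m$ each distance has to be witnessed by one of the $m$ coordinates. In a norm of our
choice it may be witnessed by any linear combination of coordinates that is $1$-Lipschitz. We use
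this as follows.
\begin{itemize}
\item
For each pair $u,v$ we take a function that is raised near $v$, lowered near $u$, and zero
elsewhere. It separates the pair by the \emph{sum} of two radii, where the first step of
Matou\v{s}ek's argument gains one radius.
\item
This shortens all radii in the alternating argument by half a step, and therefore lowers the
distortion by one.
\item
There are quadratically many such functions, too many to serve as coordinates. But each has small
support, and Theorem~\ref{t:Sparse} places all of them near one subspace of small dimension.
\end{itemize}
The proof of Theorem~\ref{t:Sparse} uses two standard tools: the greedy spanner of Alth\"{o}fer,
Das, Dobkin, Joseph, and Soares \cite{ADD93}, and the approximate preservation of inner products
under Gaussian projections \cite{JL84}. They are joined by a factorization of the difference
quotients of a sparse Lipschitz function through Hilbert space, Lemma~\ref{l:Factor}c).
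For the equilateral metric, Theorem~\ref{t:Sparse} amounts to uniform approximation of sparse
vectors, which is covered by the width estimates of Kashin \cite{Kas77} and of Garnaev and
Gluskin \cite{GG84}. Sparse recovery in the dual (Earth Mover) norm has been studied for planar
grids \cite{IP11}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Overview}

Section~\ref{s:Tests} rephrases the problem in terms of spaces of functions and introduces the
functions that witness distances. Section~\ref{s:Sparse} proves the approximation theorem.
Section~\ref{s:Main} combines both and draws the consequences. Section~\ref{s:Conclusion} lists
what remains open.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Norming Subspaces and Witnesses of Distance}
\label{s:Tests}

It is convenient to construct the linear functionals first and to read off the norm afterwards.
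Fix an $n$-point metric space $(X,d)$.

\begin{definition}
\label{d:Norming}
\begin{enumerate}
\item[a)]
For $f:X\to\IR$ let $\lip{f}:=\max_{x\neq y}|f(x)-f(y)|/d(x,y)$ and
$\supp f:=\{x:f(x)\neq0\}$. Call $f$ \emph{$M$-sparse} if $|\supp f|\leq M$.
\item[b)]
Write $\ball(x,r)$ and $\cball(x,r)$ for the open and the closed ball, with $\ball(x,\infty)=X$.
For non-empty $A\subseteq X$ let $d_A(x):=\min_{a\in A}d(x,a)$, and let $d_\emptyset:=0$.
Note that $\lip{d_A}\leq1$.
\item[c)]
A linear subspace $V\subseteq\IR^X$ is \emph{$D$-norming} if for all $u\neq v$ there is a
$\varphi\in V$ with $\lip{\varphi}\leq1$ and $|\varphi(v)-\varphi(u)|\geq d(u,v)/D$.
\end{enumerate}
\end{definition}
The following duality is folklore.

\begin{observation}
\label{o:Duality}
If $\IR^X$ has a $D$-norming subspace of dimension $m$, then $X$ embeds with distortion $D$ into a
normed space of dimension at most $m$.
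\end{observation}

\begin{myexample}
\label{x:Graph}
Let $X$ be a connected graph with its path metric, and let $u,v$ be distinct and non-adjacent. The
function with value $1$ at $v$, value $-1$ at $u$, and value $0$ elsewhere is $1$-Lipschitz and
$2$-sparse. It separates $u$ from $v$ by $2$. A non-negative $1$-Lipschitz function that achieves
this separation must be positive on all neighbours of $u$ or on all neighbours of $v$.
\end{myexample}
In a general metric space we replace the two single points by the largest balls that contain few
points. More generally we record the radii at which the size of a ball passes the terms of a
geometric progression.

\begin{definition}
\label{d:Radii}
Fix an integer $k\geq2$ and put $N:=n^{1/k}$.
\begin{enumerate}
\item[a)]
For $x\in X$ and $1\leq j\leq k-1$ let
$\rho_j(x):=\min\big\{r\geq0:|\cball(x,r)|\geq N^j\big\}$. Let $\rho_k(x):=\infty$.
\item[b)]
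The \emph{gaps} of an ordered pair $u\neq v$ are
\begin{eqnarray*}
\gamma_0(u,v) &:=& \min\big\{\rho_1(u)+\rho_1(v),\;d(u,v)\big\} \enspace, \\
\gamma_j(u,v) &:=& \min\big\{\rho_{j+1}(v)-\rho_j(u),\;d(u,v)-2\rho_j(u)\big\}
\qquad(1\leq j\leq k-1) \enspace.
\end{eqnarray*}
\end{enumerate}
\end{definition}
By minimality of the radii, and because $|X|=N^k$,
\begin{equation}
\label{e:Sizes}
\big|\cball\big(x,\rho_j(x)\big)\big|\geq N^j \quad(1\leq j<k), \qquad
\big|\ball\big(x,\rho_j(x)\big)\big|\leq N^j \quad(1\leq j\leq k) \enspace.
\end{equation}
Each gap has a witness, and one of the gaps is large:

\begin{lemma}
\label{l:Tests}
Let $u,v\in X$ be distinct.
\begin{enumerate}
\item[a)]
There is a $\lfloor2N\rfloor$-sparse function $f_{u,v}$ with $\lip{f_{u,v}}\leq1$ and
$f_{u,v}(v)-f_{u,v}(u)=\gamma_0(u,v)$.
\item[b)]
Let $1\leq j\leq k-1$ and $\gamma_j(u,v)>0$. Form $A\subseteq X$ by including each point
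independently with probability $p_j:=1/(2N^{j+1})$. Then
$d_A(v)-d_A(u)\geq\gamma_j(u,v)$ holds with probability at least $1/(8N)$.
\item[c)]
For some $j\in\{0,\ldots,k-1\}$,
\[ \max\big\{\gamma_j(u,v),\gamma_j(v,u)\big\}\;\geq\;\frac{d(u,v)}{2k-2} \enspace. \]
\end{enumerate}
\end{lemma}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Proofs}

\begin{proof}[Observation~\ref{o:Duality}]
Let $\varphi_1,\ldots,\varphi_m$ be a basis of the subspace. Fix $x_0\in X$ and put
$\Phi(x):=\big(\varphi_i(x)-\varphi_i(x_0)\big)_{i\leq m}\in\IR^m$. The convex hull of the vectors
$\big(\Phi(x)-\Phi(y)\big)/d(x,y)$, $x\neq y$, is compact and symmetric. It is thus the unit ball
of a norm on its linear span $Z$. This span contains $\Phi(X)$, and
$\|\Phi(x)-\Phi(y)\|\leq d(x,y)$ by construction.

If $\varphi=\sum_iw_i\varphi_i$ has $\lip{\varphi}\leq1$, then the functional $\langle w,\cdot\rangle$
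has absolute value at most $1$ on the above vectors, hence on the unit ball. Therefore
$\|\Phi(v)-\Phi(u)\|\geq|\varphi(v)-\varphi(u)|$, and a suitable $\varphi$ makes the right side at
least $d(u,v)/D$.
\qed\end{proof}

\begin{proof}[Lemma~\ref{l:Tests}]
Abbreviate $\Delta:=d(u,v)$.
\begin{enumerate}
\item[a)]
Choose $0\leq s\leq\rho_1(u)$ and $0\leq t\leq\rho_1(v)$ with $s+t=\gamma_0(u,v)\leq\Delta$, and let
\[ f(x)\;:=\;\max\{0,\,t-d(v,x)\}\;-\;\max\{0,\,s-d(u,x)\} \enspace. \]
The two terms are $1$-Lipschitz and have the disjoint supports $\ball(v,t)$ and $\ball(u,s)$.
By (\ref{e:Sizes}) each support has at most $N$ points. Since $s,t\leq\Delta$, we have $f(v)=t$ and
$f(u)=-s$. On a pair of points where one of the two terms vanishes identically, the Lipschitz
condition is inherited from the other term. Every remaining pair consists of some
$x\in\ball(v,t)$ and some $y\in\ball(u,s)$, and then
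\[ 0\;\leq\;f(x)-f(y)\;=\;s+t-d(v,x)-d(u,y)\;\leq\;\Delta-d(v,x)-d(u,y)\;\leq\;d(x,y) \enspace. \]
\item[b)]
Let $\sigma:=\rho_j(u)+\gamma_j(u,v)$. Then $\sigma\leq\rho_{j+1}(v)$ and
$\rho_j(u)+\sigma\leq\Delta$. So $B_1:=\cball\big(u,\rho_j(u)\big)$ and $B_2:=\ball(v,\sigma)$ are
disjoint, with $|B_1|\geq N^j$ and $|B_2|\leq N^{j+1}$ by (\ref{e:Sizes}). The set $A$ meets $B_1$
with probability at least $1-e^{-1/(2N)}\geq1/(4N)$. Independently of this, it avoids $B_2$ with
probability at least $1-p_j|B_2|\geq1/2$. If both happen, then $d_A(u)\leq\rho_j(u)$ and
$d_A(v)\geq\sigma$.
\item[c)]
Let $g:=\Delta/(2k-2)$ and suppose that all gaps of $(u,v)$ and of $(v,u)$ are smaller than $g$.
We show by induction on $j=1,\ldots,k$ that
\begin{equation}
\label{e:Induction}
\min\big\{\rho_j(u),\rho_j(v)\big\}\;<\;\big(j-\tfrac{1}{2}\big)\cdot g \enspace.
\end{equation}
Since $g<\Delta$, the assumption $\gamma_0(u,v)<g$ means $\rho_1(u)+\rho_1(v)<g$. This gives the
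case $j=1$. Now let (\ref{e:Induction}) hold for some $j\leq k-1$. By symmetry we may assume that
the minimum is attained at $u$. Then
\[ \Delta-2\rho_j(u)\;>\;(2k-2)\,g-(2j-1)\,g\;\geq\;g \enspace. \]
Hence $\gamma_j(u,v)<g$ forces $\rho_{j+1}(v)<\rho_j(u)+g<(j+\frac{1}{2})\,g$, which completes the
induction. For $j=k$, inequality (\ref{e:Induction}) contradicts $\rho_k\equiv\infty$.
\qed\end{enumerate}\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Approximating Sparse Lipschitz Functions}
\label{s:Sparse}

By Lemma~\ref{l:Tests}b), about $kN\log n$ random functions $d_A$ take care of all gaps
$\gamma_j$ with $j\geq1$. The functions $f_{u,v}$, on the other hand, may span a space of
dimension $n-1$ or more. We replace them by approximations.

\begin{theorem}
\label{t:Sparse}
Let $(X,d)$ have $n$ points, let $M\geq1$ be an integer, and let $0<\delta\leq1$. Let $\calF$ be a
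non-empty finite set of $M$-sparse functions $f:X\to\IR$ with $\lip{f}\leq1$. Put
$r:=\lceil\log_2(2M)\rceil$. Then there is a subspace $V\subseteq\IR^X$ of dimension at most
\[ m\;:=\;\Big\lceil 456\cdot M\cdot(2r-1)^2\cdot\delta^{-2}\cdot\ln\big(4n^2|\calF|\big)\Big\rceil \]
such that every $f\in\calF$ admits some $\varphi\in V$ with $\lip{f-\varphi}\leq\delta$.
\end{theorem}
A small uniform error would not be enough here, since $X$ may contain pairs of points that are
arbitrarily close. We must approximate all difference quotients, and these do not form a sparse
vector: there are up to $\binom{M}{2}$ of them inside the support, and up to $Mn$ between the
support and its complement. A spanner reduces the first kind to $\calO(M)$. Those of the second
kind depend on $f$ through a single value $f(y)$, and one unit vector per point of the support
turns out to encode all of them at once.

For a graph on the vertex set $X$ we give each edge $e$ an arbitrary orientation $e=(y,z)$ and write
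\[ \ell(e)\;:=\;d(y,z), \qquad \nabla_eh\;:=\;\big(h(y)-h(z)\big)/\ell(e) \quad\text{for } h\in\IR^X \enspace. \]

\begin{lemma}
\label{l:Factor}
For $X$, $M$, and $r$ as in Theorem~\ref{t:Sparse}, there is a simple graph $(X,E)$ with the
following properties.
\begin{enumerate}
\item[a)]
Every $h\in\IR^X$ satisfies $\lip{h}\leq(2r-1)\cdot\max_{e\in E}|\nabla_eh|$.
\item[b)]
Every $S\subseteq X$ with $|S|\leq M$ contains both endpoints of at most $2M$ edges.
\item[c)]
There is a Hilbert space $\calH$ with vectors $b_e$ for $e\in E$, and vectors $a_f$ for all
$M$-sparse $f$ with $\lip{f}\leq1$, such that
\[ \langle a_f,b_e\rangle\;=\;\nabla_ef, \qquad \|a_f\|^2\;\leq\;19M, \qquad \|b_e\|^2\;=\;3 \enspace. \]
\end{enumerate}
\end{lemma}
We also need the usual form of the Johnson--Lindenstrauss Lemma for inner products.

\begin{fact}
\label{f:JL}
Let $g_1,\ldots,g_m$ be independent standard Gaussian vectors in a finite-dimensional Euclidean
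space. For all vectors $a,b$ in that space and all $0<\tau<1$,
\[ \Pr\Big[\,\Big|\tfrac{1}{m}\sum\nolimits_i\langle g_i,a\rangle\langle g_i,b\rangle-\langle a,b\rangle\Big|
\;>\;\tau\,\|a\|\,\|b\|\,\Big]\;\leq\;4\,e^{-m\tau^2/8} \enspace. \]
\end{fact}
Indeed one may assume $a,b$ to be unit vectors. The claim then follows by polarization from the
tail bound $\Pr\big[|\chi^2_m/m-1|>\tau\big]\leq2e^{-m\tau^2/8}$, applied to $a+b$ and to $a-b$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Proofs}

\begin{proof}[Lemma~\ref{l:Factor}]
We use the greedy construction of \cite{ADD93}. Go through the pairs $\{y,z\}$ in order of
non-decreasing distance. Add $\{y,z\}$ as an edge of length $d(y,z)$ unless the edges chosen so
far contain a path from $y$ to $z$ of length at most $(2r-1)\,d(y,z)$.

The resulting graph has no cycle with $2r$ or fewer edges. For in such a cycle the edge added last
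would be a longest one, and the at most $2r-1$ other edges would have prevented its addition.
\begin{enumerate}
\item[a)]
Any two points $x,y$ are joined by a path of length at most $(2r-1)\,d(x,y)$. Sum the increments
of $h$ along this path.
\item[b)]
Suppose that $S$ spans more than $2M\geq2|S|$ edges. Repeatedly deleting vertices of degree at most
$2$ from the induced graph cannot remove all of them. So there is a non-empty subgraph on at most
$M$ vertices with minimum degree at least $3$. In it, at least $3\cdot2^{r-1}>M$ non-backtracking
walks with $r$ edges start from any given vertex. Two of them have the same endpoint. In a forest
a non-backtracking walk is determined by its endpoints, so the union of these two walks contains
a cycle. This cycle has at most $2r$ edges, a contradiction.
\item[c)]
Define vectors in $L^2(0,\infty)$ by $\xi_0:=0$ and $\xi_s:=s^{-1}\cdot\mathbf{1}_{(0,s^2)}$ for
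real $s\neq0$. The latter are unit vectors. For $s\neq0$ and $\ell>0$ we have
$\langle\xi_s,\xi_\ell\rangle=\min\{s^2,\ell^2\}/(s\ell)$. Hence for all real $s$ and all $\ell>0$,
\begin{equation}
\label{e:Kernel}
|\langle\xi_s,\xi_\ell\rangle|\;\leq\;1, \qquad\text{and}\qquad
\langle\xi_s,\xi_\ell\rangle\;=\;s/\ell \quad\text{if } |s|\leq\ell \enspace.
\end{equation}
For $f$ as in the statement and $e=(y,z)\in E$, consider the remainder
\[ R_f(e)\;:=\;\nabla_ef\;-\;\big\langle\xi_{f(y)},\xi_{\ell(e)}\big\rangle
\;+\;\big\langle\xi_{f(z)},\xi_{\ell(e)}\big\rangle \enspace. \]
It satisfies $|R_f(e)|\leq3$. If $f$ vanishes at one endpoint of $e$, then the Lipschitz condition
gives $|f(y)|,|f(z)|\leq\ell(e)$, and (\ref{e:Kernel}) yields $R_f(e)=0$. So $R_f$ is non-zero only
on edges inside $\supp f$. By b) there are at most $2M$ of these, whence $\sum_eR_f(e)^2\leq18M$.

Now let $\calH$ be the orthogonal sum of $\IR^E$ and of one copy of $L^2(0,\infty)$ for each
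$x\in X$. Let $a_f$ have component $R_f$ in $\IR^E$ and component $\xi_{f(x)}$ in the copy for $x$.
Then $\|a_f\|^2\leq18M+M$. For $e=(y,z)$ let $b_e$ have the unit coordinate vector of $e$ as its
component in $\IR^E$, component $\xi_{\ell(e)}$ in the copy for $y$, component $-\xi_{\ell(e)}$ in
the copy for $z$, and zero elsewhere. Then $\|b_e\|^2=3$, and $\langle a_f,b_e\rangle=\nabla_ef$ by
the definition of $R_f$.
\qed\end{enumerate}\end{proof}

\begin{proof}[Theorem~\ref{t:Sparse}]
Take the graph and the vectors from Lemma~\ref{l:Factor}. Let $\calH_0$ be the finite-dimensional
span of $\{a_f:f\in\calF\}$, and let $b'_e$ be the orthogonal projection of $b_e$ onto $\calH_0$.
Fix $x_0\in X$.

We first associate a function with every vector of $\calH_0$. For $a=\sum_fc_fa_f$ put
\[ Ta\;:=\;\sum\nolimits_fc_f\cdot\big(f-f(x_0)\big)\;\in\;\IR^X \enspace. \]
This function vanishes at $x_0$, and Lemma~\ref{l:Factor}c) gives
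\begin{equation}
\label{e:Gradient}
\nabla_e(Ta)\;=\;\langle a,b_e\rangle\;=\;\langle a,b'_e\rangle \qquad\text{for all } e\in E \enspace.
\end{equation}
By Lemma~\ref{l:Factor}a), these two properties determine the function. So $Ta$ does not depend on
the choice of the coefficients $c_f$, and $T:\calH_0\to\IR^X$ is a well-defined linear map.

Let $g_1,\ldots,g_m$ be independent standard Gaussian vectors in $\calH_0$. Let $V$ be the span of
$Tg_1,\ldots,Tg_m$, and for $f\in\calF$ put
\[ \varphi_f\;:=\;\tfrac{1}{m}\sum\nolimits_i\langle g_i,a_f\rangle\cdot Tg_i\;\in\;V \enspace. \]
By (\ref{e:Gradient}),
\[ \nabla_e(\varphi_f-f)\;=\;\tfrac{1}{m}\sum\nolimits_i\langle g_i,a_f\rangle\langle g_i,b'_e\rangle
\;-\;\langle a_f,b'_e\rangle \enspace. \]
Here $\|a_f\|\,\|b'_e\|\leq\sqrt{57M}$. Apply Fact~\ref{f:JL} with
$\tau:=\delta\big/\big((2r-1)\sqrt{57M}\big)$. As $456=8\cdot57$, the choice of $m$ ensures
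$m\tau^2/8\geq\ln(4n^2|\calF|)$. So for each $f$ and $e$ the bound
\[ |\nabla_e(\varphi_f-f)|\;\leq\;\delta/(2r-1) \]
fails with probability at most $1/(n^2|\calF|)$. There are fewer than $n^2|\calF|/2$ pairs $(f,e)$.
Hence some choice of $g_1,\ldots,g_m$ satisfies all these bounds, and then
$\lip{\varphi_f-f}\leq\delta$ for all $f\in\calF$ by Lemma~\ref{l:Factor}a).
\qed\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Main Theorem and Separation from Universal Hosts}
\label{s:Main}

The two kinds of witnesses together span a small norming subspace.

\begin{theorem}[Main Theorem]
\label{t:Main}
There is an absolute constant $C$ with the following property. Let $k$ and $n$ be integers with
$2\leq k\leq\log_2n$, and let $0<\varepsilon\leq1$. Then every $n$-point metric space embeds with
distortion $2k-2+\varepsilon$ into a normed space of dimension at most
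\[ C\cdot k^2\cdot\varepsilon^{-2}\cdot n^{1/k}\cdot\log^3n \enspace. \]
\end{theorem}
Larger values of $k$ are of no interest, since $n^{1/k}\leq2$ for them.

\begin{corollary}
\label{c:Separation}
Let $D$ be fixed and $n\to\infty$.
\begin{enumerate}
\item[a)]
For $D>2$ we have $\ind(n,D)\leq\calO\big(n^{1/\lceil D/2\rceil}\log^3n\big)$.
\item[b)]
Let $2k-2<D<2k-1$. If $k\in\{2,3,4,6\}$, then
\[ \frac{\uni(n,D)}{\ind(n,D)}\;\geq\;\Omega\Big(n^{\frac{1}{k(k-1)}}\big/\log^3n\Big) \enspace. \]
Under the Erd\H{o}s Girth Conjecture this holds for every integer $k\geq2$.
\item[c)]
For $2<D<3$ the exponent in a) is optimal: $\ind(n,D)=n^{1/2+o(1)}$.
\end{enumerate}
\end{corollary}
The lower bound in Item~c) is not new. It is the sign-pattern argument of \cite{AR92,Mat96} applied
to projective planes, and we include it for completeness.

\begin{myremark}
\label{r:Threshold}
In Theorem~\ref{t:Main} the parameter $\varepsilon$ may tend to zero with $n$. For fixed $k$ and
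$\varepsilon=1/\log_2n$ one obtains distortion $2k-2+o(1)$ in dimension $\calO(n^{1/k}\log^5n)$.
No bound of the form $2k-2-c$ with a constant $c>0$ can hold for all $k\geq2$, as the case $k=2$
would contradict Fact~\ref{f:Known}c).
\end{myremark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Proofs}

\begin{proof}[Theorem~\ref{t:Main}]
Use the notation of Definition~\ref{d:Radii}, and put $K:=2k-2$ and $\delta:=\varepsilon/(4k^2)$.

For each $j=1,\ldots,k-1$ draw $m_1:=\lceil8N\ln(2kn^2)\rceil$ independent random sets as in
Lemma~\ref{l:Tests}b). Consider a triple $(u,v,j)$ with $\gamma_j(u,v)>0$. The probability that none
of the sets drawn for $j$ satisfies $d_A(v)-d_A(u)\geq\gamma_j(u,v)$ is at most
$e^{-m_1/(8N)}\leq1/(2kn^2)$. There are fewer than $kn^2$ triples, so we can fix the sets in such a
way that every triple is served by one of them. Let $V_1$ be the span of the corresponding
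$(k-1)\,m_1$ functions $d_A$.

Next apply Theorem~\ref{t:Sparse} with $M:=\lfloor2N\rfloor$ and the above $\delta$ to the fewer
than $n^2$ functions $f_{u,v}$ of Lemma~\ref{l:Tests}a). Call the resulting subspace $V_0$.

We claim that $V_0+V_1$ is $(K+\varepsilon)$-norming. Let $u\neq v$ and $\Delta:=d(u,v)$. By
Lemma~\ref{l:Tests}c), after exchanging $u$ and $v$ if necessary, $\gamma_j(u,v)\geq\Delta/K$ holds
for some $j$. If $j\geq1$, one of the functions $d_A\in V_1$ separates the pair by at least
$\Delta/K$. If $j=0$, take $\varphi\in V_0$ with $\lip{\varphi-f_{u,v}}\leq\delta$. Then
$\psi:=\varphi/(1+\delta)$ is $1$-Lipschitz and
\[ \psi(v)-\psi(u)\;\geq\;\frac{\gamma_0(u,v)-\delta\Delta}{1+\delta}
\;\geq\;\Delta\cdot\frac{1-K\delta}{K(1+\delta)}\;\geq\;\frac{\Delta}{K+\varepsilon} \enspace. \]
The last inequality is equivalent to $K\delta\,(K+1+\varepsilon)\leq\varepsilon$, which holds
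because $K(K+2)\leq4k^2$. This proves the claim.

It remains to count dimensions. Since $k\leq\log_2n$, we have $\dim V_1\leq\calO(kN\log n)$. For the
same reason the parameter $r$ of Theorem~\ref{t:Sparse} satisfies
$r\leq3+(\log_2n)/k\leq4(\log_2n)/k$. Therefore
\[ \dim V_0\;\leq\;\calO\Big(N\cdot\frac{\log^2n}{k^2}\cdot\frac{k^4}{\varepsilon^2}\cdot\log n\Big)
\;=\;\calO\big(k^2\varepsilon^{-2}N\log^3n\big) \enspace, \]
with absolute implied constants. Observation~\ref{o:Duality} concludes the proof.
\qed\end{proof}

\begin{proof}[Corollary~\ref{c:Separation}]
\begin{enumerate}
\item[a)]
The integer $k:=\lceil D/2\rceil$ satisfies $k\geq2$ and $2k-2<D$. Apply Theorem~\ref{t:Main} with
$\varepsilon:=\min\{1,D-2k+2\}$ to all $n\geq2^k$.
\item[b)]
Here $\lceil D/2\rceil=k$. Combine a) with Fact~\ref{f:Known}b) for $j:=k-1$.
\item[c)]
The upper bound is a). For the lower bound let $q$ be a prime, and let $G$ be the incidence graph
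of the projective plane of order $q$. The plane has $n_0:=q^2+q+1$ points and as many lines. The
graph $G$ has $m:=(q+1)\,n_0$ edges and girth $6$.

To an assignment $\sigma$ of signs to the edges of $G$ associate a graph $G_\sigma$ on $3n_0$
vertices. Each point $p$ is split into $p^+$ and $p^-$, and a line $L$ through $p$ is joined to
$p^{\sigma(p,L)}$ only. A path from $p^+$ to $p^-$ in $G_\sigma$ projects to a closed walk in $G$
without repeated edges, so it has at least $6$ edges. Equip the vertices of $G_\sigma$ with the
graph distance truncated at $6$.

Let $t:=\ind(3n_0,D)$, and let $\Phi$ embed this metric space with distortion $D$ into $\IR^t$ with
some norm. Then $\|\Phi(p^+)-\Phi(p^-)\|\geq6/D>2$. So there are a functional $w_p$ of norm $1$ and
a real number $\theta_p$ with
\[ w_p\big(\Phi(p^+)\big)\;>\;\theta_p+1 \qquad\text{and}\qquad
w_p\big(\Phi(p^-)\big)\;<\;\theta_p-1 \enspace. \]
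For each edge $(p,L)$ of $G$, the vector $\Phi(L)$ lies within distance $1$ of
$\Phi\big(p^{\sigma(p,L)}\big)$. Hence $w_p\big(\Phi(L)\big)-\theta_p$ has the sign $\sigma(p,L)$.

These $m$ expressions are fixed quadratic polynomials in $s:=(2t+1)\,n_0$ real variables, namely the
coordinates of all $w_p$ and $\Phi(L)$ and the numbers $\theta_p$. We have shown that they attain
all $2^m$ patterns of non-zero signs. By Warren's Theorem \cite{War68}, $m$ quadratic polynomials in
$s\leq m$ variables attain at most $(8em/s)^s$ such patterns. So either $s>m$ or
$2^{m/s}\leq8em/s$. In both cases $m/s<8$, that is, $2t+1>(q+1)/8$. Finally, $\ind(n,D)$ is
non-decreasing in $n$, and Bertrand's Postulate provides a prime $q\geq\Omega(\sqrt{n})$ with
$3n_0\leq n$.
\qed\end{enumerate}\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Conclusion and Outlook}
\label{s:Conclusion}

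Dimension $n^{1/k+o(1)}$ suffices for every distortion above $2k-2$ once the norm may depend on the
metric. By Corollary~\ref{c:Separation}b), this dependence cannot be removed. The gain comes from
letting linear combinations of the coordinates witness distances: a space of dimension nearly
linear in $M$ has room for a separate $M$-sparse witness for each pair of points.

We have used a witness of both signs only at the first level of the alternating argument. At the
higher levels the natural witnesses have large supports, and Theorem~\ref{t:Sparse} does not apply
to them. This leaves the following open.

\begin{myquestion}
\label{q:Future}
\begin{enumerate}
\item[a)]
Is the exponent $1/\lceil D/2\rceil$ optimal for all $D>2$? The first undecided case is whether
some distortion below $4$ can always be attained in dimension $n^{1/2-c}$ with a constant $c>0$.
\item[b)]
What happens at the even integers themselves? For example, is $\ind(n,2)$ linear in $n$?
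\item[c)]
Does Corollary~\ref{c:Separation}b) hold for all $k$ without the Girth Conjecture?
\item[d)]
Is the factor $(2r-1)^2$ in Theorem~\ref{t:Sparse}, which comes from the spanner, necessary?
\end{enumerate}
\end{myquestion}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
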